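# Cost of fast controls for a Schrödinger equation with a potential on tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bourgain, Burq and Zworski proved that the Schrödinger equation with a bounded real potential on a two-dimensional torus is controllable from any open set in any time $T$. Their argument is by contradiction and gives no information on the cost as $T\to0$. We prove that this cost is at most $\exp(C/T^2)$. We also show that no bound of the form $\exp(CT^{-\gamma})$ holds in higher dimensions. For each $d\ge3$ there are a flat torus and an arbitrarily small continuous potential for which the cost exceeds $\exp(\exp(c/T))$ along a sequence of times tending to zero.

## 1. Introduction

We study the price of steering the system
$$i\partial_t y+\Delta y-Vy=\mathbf 1_\omega\, g\qquad\text{on }(0,T)\times M$$
when the time $T$ is short. Here $M=\prod_{j=1}^d\mathbb R/2\pi\ell_j\mathbb Z$ carries its normalized measure, $\omega\subset M$ is nonempty and open, and $V\in L^\infty(M;\mathbb R)$. We write $M=\mathbb T^d$ when all $\ell_j=1$, and $\|\cdot\|$ for the $L^2$ norm. Set
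$$P=-\Delta+V,\qquad S(t)=e^{-itP},\qquad \mathcal O_J(u)=\Big(\int_J\|S(t)u\|^2_{L^2(\omega)}\,dt\Big)^{1/2},\qquad \mathcal O_T=\mathcal O_{(0,T)}.$$
Let $\mathcal C(T)=\mathcal C(T,V)\in(0,\infty]$ be the best constant in $\|u\|\le\mathcal C(T)\,\mathcal O_T(u)$. By duality [4], this is the $L^2$ cost of driving a unit datum to zero in time $T$.

**Theorem 1.1.** *Let $d=2$. For every $\omega$ and $V$ there is $C>0$ such that, for all $T\in(0,1]$,*
$$\|u\|\le e^{C/T^2}\,\mathcal O_T(u)\qquad\text{for all }u\in L^2(M),\tag{1.1}$$
$$\|u\|\le e^{C/T}\,\mathcal O_T(u)\qquad\text{if }u=\mathbf 1_{P\ge CT^{-4}}\,u.\tag{1.2}$$

When $\ell_1=\ell_2=1$, we say that $\omega$ *misses a cross* if there is a nonempty open interval $I\subset\mathbb T$ such that $x_1\notin I$ and $x_2\notin I$ for all $x\in\omega$. Every small ball has this property.

**Theorem 1.2.** *Let $M=\mathbb T^d$ with $d\ge4$, or $M=\mathbb T^2\times\mathbb R/2\pi\ell\mathbb Z$ with $\ell$ in a certain dense $G_\delta$ subset of $(0,\infty)$. Assume that $\omega$ misses a cross. Then there are $c>0$, a real continuous $V$ with arbitrarily small sup norm, and times $T_n\to0$ such that*
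$$\mathcal C(T_n,V)\ge\exp\big(e^{c/T_n}\big).$$

For $V=0$ and under the geometric control condition, controllability is due to Lebeau [13]. Miller [15] showed that the cost is then at most $e^{C/T}$, and that it is at least $e^{c/T}$ whenever $\overline\omega\ne M$. On tori no geometric condition is needed. This was found by Haraux [7] and Jaffard [9] for the free equation. Potentials were treated by Burq and Zworski [3] and by Bourgain, Burq and Zworski [2] in dimension two, and by Anantharaman and Macià [1] on $\mathbb T^d$. In particular, for $M=\mathbb T^d$ the constants in Theorem 1.2 are finite by [1].

The proofs in [1, 2, 3] use semiclassical measures and contradiction. Quantitative estimates were obtained for the free equation by Tenenbaum and Tucsnak [21] and by Le Balc'h and Yu [12], and with potentials in one dimension by Su, Sun and Yuan [20]. To our knowledge, no bound on the growth of $\mathcal C(T)$ was known for a general potential and a general open set in dimension $d\ge2$.

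Two standard tools do not provide one. A perturbation argument compares an error $T\|V\|_\infty$ with a signal of size $e^{-c/T}$. Resolvent criteria [16, 6] reach small times when
$$\|u\|\le m(E)\|(P-E)u\|+C\|u\|_{L^2(\omega)}$$
holds with $m(E)\to0$, and this fails as soon as a closed geodesic misses $\overline\omega$.

Our starting point is an idea that Krieger and Xiang [11] introduced for the linear KdV equation. From one almost invisible state they produce others by applying the generator. Compactness bounds the number of independent states obtained in this way, so the chain must close up after a known number of steps.

Here the badly observed states form an infinite-dimensional space, but only $O(1/T)$ of its dimensions meet a given window of high energies. We run the chain inside each window, using time translations in place of the generator. When it closes we obtain a linear recurrence, which prolongs the observation from time $T$ to time $2T$. The loss is exponential in the length of the chain, whereas it is doubly exponential in [11]. Cancelling finitely many modes by time translations goes back to Haraux [7], and the prolongation is a vector-valued relative of Turán's lemma [18].

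Theorem 1.1 follows from two statements, in which $d=2$.

**Proposition 1.3.** *There are $C_1,T_1>0$ such that, for $T\le T_1$ and $u\in L^2(M)$,*
$$\|\mathbf 1_{P\ge C_1T^{-4}}\,u\|\le e^{C_1/T}\,\mathcal O_{(-T,3T)}(u)+\tfrac14\|u\|.$$

**Proposition 1.4.** *There is $C_2>0$ such that, for $T\le1$, $\Lambda\ge C_2/T$ and $u\in L^2(M)$,*
$$\|\mathbf 1_{P<\Lambda^2}\,u\|\le e^{C_2\Lambda}\,\mathcal O_{(-T,T)}(u)+\tfrac14\|u\|.$$

Indeed, add the two inequalities with $\Lambda=\sqrt{C_1}\,T^{-2}$ and absorb $\frac12\|u\|$. Since $S(t)$ is unitary, the interval $(-T,3T)$ may be translated to $(0,4T)$. This gives (1.1) for small times, and Proposition 1.3 alone gives (1.2). The remaining times are covered by the monotonicity of $\mathcal C$, after enlarging $C$.

The two propositions are proved in Section 3 and Theorem 1.2 in Section 4.

**Remark 1.5.** By reflection, Theorem 1.1 also holds in a rectangle with Dirichlet or Neumann conditions. The only non-constructive ingredient of $C$ is the value of $\mathcal C$ at one fixed time. Corollary 4.4 shows that this value cannot be bounded in terms of $\|V\|_\infty$.

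## 2. Some properties of the flow $S(t)$

In this section and the next one, $d=2$. We use two known results.

**(A)** [2] For every $T>0$, $\mathcal C(T)<\infty$.

**(B)** There is $C_{\rm sp}>0$ such that $\|w\|\le e^{C_{\rm sp}\sqrt E}\|w\|_{L^2(\omega)}$ whenever $E\ge1$ and $w=\mathbf 1_{P\le E}\,w$. This is the spectral inequality of Jerison and Lebeau [10]; for bounded potentials see [17, 14].

Let $\Gamma^*=\prod_j\ell_j^{-1}\mathbb Z$ be the lattice of frequencies. Fix a real trigonometric polynomial $a=\sum a_ke^{ik\cdot x}$ with $a\le\mathbf 1_\omega$ and $a_0>0$. To find one, take a continuous $b$ with $0\le b\le\mathbf 1_\omega$ and $\int b=4\epsilon>0$, and approximate $b-\epsilon$ uniformly within $\epsilon$. Let $\mathcal F$ be the finite set of nonzero frequencies of $a$, and let $\alpha=\sum_{k\in\mathcal F}|a_k|$. Fix $R\ge8\alpha/a_0$ with $R\ge|k|^2$ on $\mathcal F$. For $0<\tau\le1$, let $\Pi_\tau$ be the Fourier projection on
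$$\mathcal B_\tau=\{\xi\in\Gamma^*:\ |k\cdot\xi|\le R/\tau\ \text{ for some }k\in\mathcal F\}.$$

**Lemma 2.1.** *There are $A=A(M,\omega)\ge1$ and $\tau_0=\tau_0(M,\omega,\|V\|_\infty)\in(0,1]$ such that*
$$\|v\|\le A\big(\tau^{-1/2}\mathcal O_\tau(v)+\|\Pi_\tau v\|\big),\qquad 0<\tau\le\tau_0,\quad v\in L^2(M).$$

*Proof.* Write $v=\sum v_\xi e^{i\xi\cdot x}$. Since $a\le\mathbf 1_\omega$,
$$\frac1\tau\int_0^\tau\|e^{it\Delta}v\|^2_{L^2(\omega)}dt\ \ge\ a_0\|v\|^2-\sum_{k\in\mathcal F}|a_k|\sum_\xi|v_\xi||v_{\xi+k}|\min\Big(1,\frac{2}{\tau\,\big|2k\cdot\xi+|k|^2\big|}\Big).$$
If $\xi\notin\mathcal B_\tau$, the minimum is at most $2/R$. The double sum is therefore at most
$$\frac{2\alpha}R\|v\|^2+\alpha\|\Pi_\tau v\|\,\|v\|\le\frac{a_0}2\|v\|^2+\frac{\alpha^2}{a_0}\|\Pi_\tau v\|^2.$$
This proves the inequality for the free flow, with some constant $A_0\geq1$. By Duhamel's formula, $\|S(t)v-e^{it\Delta}v\|\le t\|V\|_\infty\|v\|$. So we may take $A=2A_0$ and any $\tau_0\le1$ with $A\tau_0\|V\|_\infty\le1$. ∎

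Next we localize in energy. Given $E$ and $D$, put
$$\delta_E(v)=\|\mathbf 1_{|P-E|>D}\,v\|,$$
and let $\Pi_{\tau,E}$ be the Fourier projection on $\{\xi\in\mathcal B_\tau:\ ||\xi|^2-E|\le4AD\}$.

**Lemma 2.2.** *Assume that*
$$0<\tau\le\tau_0,\qquad D\ge\max(\tau^{-2},\|V\|_\infty),\qquad E\ge D^2.\tag{2.1}$$
*Then, for all $v\in L^2(M)$,*
$$\|v\|\le2A\big(\tau^{-1/2}\mathcal O_\tau(v)+\|\Pi_{\tau,E}v\|+\delta_E(v)\big).\tag{2.2}$$
*Moreover, $\operatorname{rank}\Pi_{\tau,E}\le N_0/\tau$, where $N_0=N_0(M,\omega)\ge1$.*

*Proof.* Let $v_1=\mathbf 1_{|P-E|\le D}\,v$. Then $\|(-\Delta-E)v_1\|\le2D\|v\|$. Hence the part of $v_1$ with frequencies $||\xi|^2-E|>4AD$ has norm at most $\|v\|/(2A)$. It follows that
$$\|\Pi_\tau v\|\le\|\Pi_{\tau,E}v\|+\frac{\|v\|}{2A}+\delta_E(v),$$
and Lemma 2.1 gives (2.2).

For the rank, fix $k\in\mathcal F$ and a unit vector $\nu\perp k$. Suppose that $|k\cdot\xi|\le R/\tau$ and $||\xi|^2-E|\le4AD$. Then
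$$|(\xi\cdot\nu)^2-E|\le4AD+\frac{R^2}{|k|^2\tau^2}\le C'D,\qquad\text{so}\qquad\big||\xi\cdot\nu|-\sqrt E\big|\le\frac{C'D}{\sqrt E}\le C',$$
with $C'=C'(M,\omega)$. Thus $\xi$ lies in one of two rectangles with sides $O(1)$ and $O(1/\tau)$. These contain $O(1/\tau)$ points of $\Gamma^*$, and $\mathcal F$ is finite. ∎

Finally, we need filters with compact support in time. For $\eta>0$ and an integer $n\ge1$, let $\rho$ be the $n$-fold convolution of $(2\eta)^{-1}\mathbf 1_{[-\eta,\eta]}$. It is a probability density supported in $[-n\eta,n\eta]$, with Fourier transform
$$\psi(s)=\Big(\frac{\sin\eta s}{\eta s}\Big)^n.$$
By the spectral theorem, Young's inequality, Plancherel's theorem and Cauchy–Schwarz,
$$\psi(P-E)u=\int\rho(r)e^{irE}S(r)u\,dr,\qquad\|\rho\|_{L^2}^2\le\frac1{2\eta},\qquad\int\psi^2=2\pi\|\rho\|^2_{L^2}\ge\frac\pi{n\eta}.\tag{2.3}$$

## 3. Proofs of Proposition 1.3 and Proposition 1.4

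The main step is a doubling inequality for the observation. If a state is almost invisible on $(0,2\tau)$, then its translates by times up to $\tau$ are almost invisible on $(0,\tau)$. By Lemma 2.2, only $N_0/\tau$ of them can be independent. A relation between them expresses the later values of the solution through the earlier ones.

**Lemma 3.1.** *There is $C_3=C_3(M,\omega)\ge1$ such that, under (2.1), every $v\in L^2(M)$ satisfies*
$$\mathcal O_{4\tau}(v)+\delta_E(v)\le e^{C_3/\tau}\big(\mathcal O_{2\tau}(v)+\delta_E(v)\big).$$

*Proof.* Set $N=\lceil N_0/\tau\rceil$, $U=S(\tau/N)$ and $X=\mathcal O_{2\tau}(v)+\delta_E(v)$. For a polynomial $Q$, let $|Q|_1$ be the sum of the moduli of its coefficients. If $\deg Q\le N$, then
$$\mathcal O_\tau(Q(U)v)\le|Q|_1\,\mathcal O_{2\tau}(v),\qquad\delta_E(Q(U)v)\le|Q|_1\,\delta_E(v).\tag{3.1}$$

**Step 1: The chain closes.** The $N+1$ vectors $\Pi_{\tau,E}U^jv$, $0\le j\le N$, lie in a space of dimension at most $N$. So there is a polynomial $Q$ with $\deg Q\le N$, $|Q|_1=1$ and $\Pi_{\tau,E}Q(U)v=0$. By (2.2) and (3.1),
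$$\|Q(U)v\|\le2A\tau^{-1/2}X.$$

**Step 2: Moving the roots.** Factor
$$Q(z)=\kappa\prod_{|z_i|\le1}(z-z_i)\prod_{|z_i|>1}(1-z/z_i).$$
Each linear factor has $|\cdot|_1\le2$, so $|\kappa|\ge2^{-N}$. Define
$$Q_*(z)=z^{N-\deg Q}\prod_{|z_i|\le1}(z-z_i)\prod_{|z_i|>1}(z-1/\bar z_i).$$
This polynomial is monic of degree $N$, and its roots $\zeta_1,\dots,\zeta_N$ lie in the closed unit disc. In particular $|Q_*|_1\le2^N$. On the unit circle $|1-z/z_i|=|z-1/\bar z_i|$, so $|Q_*(z)|\le2^N|Q(z)|$ there. Since $U$ is unitary,
$$\|Q_*(U)v\|\le2A\,2^N\tau^{-1/2}X.\tag{3.2}$$

**Step 3: Prolongation.** For $m\in\{2N,3N\}$, divide: $z^m=FQ_*+G$ with $\deg G<N$. The quotient $F$ is the polynomial part of the expansion of $z^{m-N}\prod_i(1-\zeta_i/z)^{-1}$ at infinity. Hence
$$|F|_1\le\sum_{j=0}^{m-N}\binom{N-1+j}{j}=\binom mN\le8^N,\qquad|G|_1\le1+16^N.$$
Using (3.1), (3.2) and the trivial bound $\mathcal O_\tau(w)\le\tau^{1/2}\|w\|$, we get
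$$\mathcal O_\tau(U^mv)\le|G|_1\,\mathcal O_{2\tau}(v)+\tau^{1/2}|F|_1\,\|Q_*(U)v\|\le4A\,16^NX.$$
The left side is the observation of $v$ on $(2\tau,3\tau)$ when $m=2N$, and on $(3\tau,4\tau)$ when $m=3N$. Thus $\mathcal O_{4\tau}(v)+\delta_E(v)\le9A\,16^NX$. We conclude because $N\le(N_0+1)/\tau$ and $\tau\le1$. ∎

*Proof of Proposition 1.3.* **Step 1: One window.** Let $T\le\tau_0$, $D\ge\max(T^{-2},\|V\|_\infty)$ and $E\ge D^2$. Apply Lemma 3.1 with $\tau=T,2T,4T,\dots$ as long as $\tau\le\tau_0$. The exponents add up to at most $2C_3/T$, and the last interval of observation contains $(0,\tau_0)$. By (A),
$$\|v\|\le\mathcal C(\tau_0)\,e^{2C_3/T}\big(\mathcal O_{2T}(v)+\delta_E(v)\big),\qquad v\in L^2(M).\tag{3.3}$$

**Step 2: Choice of the filter.** Take
$$n=\lceil3C_3/T\rceil,\qquad\eta=T/n,\qquad D=e/\eta.$$
For small $T$ we have $\max(T^{-2},\|V\|_\infty)\le D\le4eC_3T^{-2}$. Put $v_E=\psi(P-E)u$ and $\Phi=\int\psi^2\ge\pi/T$.

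By (2.3) and Plancherel's theorem in the variable $E$,
$$\int_{\mathbb R}\mathcal O_{2T}(v_E)^2dE=2\pi\int_0^{2T}\!\!\int\rho(r)^2\|S(t+r)u\|^2_{L^2(\omega)}\,dr\,dt\le\Phi\,\mathcal O_{(-T,3T)}(u)^2.$$
By the spectral theorem and $|\psi(s)|\le(\eta|s|)^{-n}$,
$$\int_{\mathbb R}\delta_E(v_E)^2dE=\|u\|^2\int_{|s|>D}\psi^2\le2De^{-2n}\|u\|^2.$$
Since $\psi$ is even, the spectral theorem also gives
$$\int_{D^2}^\infty\|v_E\|^2dE\ge\frac\Phi2\,\|\mathbf 1_{P\ge D^2}\,u\|^2.$$

**Step 3: Summation.** Apply (3.3) to $v_E$ and take the $L^2$ norm over $E\ge D^2$. We obtain
$$\|\mathbf 1_{P\ge D^2}\,u\|\le\sqrt2\,\mathcal C(\tau_0)\,e^{2C_3/T}\Big(\mathcal O_{(-T,3T)}(u)+(2D/\Phi)^{1/2}e^{-3C_3/T}\|u\|\Big).$$
The coefficient of $\|u\|$ tends to zero with $T$, and $D^2\le(4eC_3)^2T^{-4}$. The proposition follows. ∎

*Proof of Proposition 1.4.* We use (B) as in the method of Lebeau and Robbiano [19]. Assume that $\Lambda\ge(2C_{\rm sp}+3)/T$ and $\Lambda^2\ge\|V\|_\infty$, so that $P\ge-\Lambda^2$. Take
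$$\eta=\Lambda^{-2},\qquad n=\lceil2C_{\rm sp}\Lambda\rceil+2.$$
Then $n\eta\le T$. Moreover $\psi(s)\ge(4/5)^n$ for $|s|\le\Lambda^2$, and $|\psi(s)|\le4^{-n}$ for $s\ge4\Lambda^2$.

Let $v=\psi(P)u$ and $v_1=\mathbf 1_{P\le4\Lambda^2}\,v$. By (2.3),
$$\|v_1\|_{L^2(\omega)}\le\|v\|_{L^2(\omega)}+4^{-n}\|u\|\le\Lambda\,\mathcal O_{(-T,T)}(u)+4^{-n}\|u\|.$$
Applying (B) to $v_1$ gives
$$\|\mathbf 1_{P<\Lambda^2}\,u\|\le(5/4)^n\|v_1\|\le(5/4)^ne^{2C_{\rm sp}\Lambda}\big(\Lambda\,\mathcal O_{(-T,T)}(u)+4^{-n}\|u\|\big).$$
Since $5/16<1/e$, the coefficient of $\|u\|$ is at most $e^{-2}<1/4$. ∎

## 4. Higher dimensional cases

The count in Lemma 2.2 fails for $d\ge3$, and we now show that Theorem 1.1 fails with it. Two families of fast waves travel in the slabs $\{x_1\in I\}$ and $\{x_2\in I\}$. A potential that couples them acts on their transverse profiles as a nonlocal operator. If their energies form a long arithmetic progression, this operator can imitate a time-dependent one. We choose it so as to cancel the exponentially small tail of a Gaussian.

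After a translation, $I\supset[-2b,2b]$ for some $b>0$. For a kernel $K$ on $\mathbb T^2$, write $(Ku)(x)=\int_{\mathbb T}K(x,y)u(y)\,dy$, with the normalized measure.

An *$\varepsilon$-hidden system on $[0,T]$* consists of:

- an integer $N\ge0$;
- smooth kernels $K_j$, $|j|\le2N$, with $K_{-j}(y,x)=\overline{K_j(x,y)}$;
- smooth functions $u_k$ on $[0,T]\times\mathbb T$, $|k|\le N$, which vanish for $x\notin I$.

We require that $\sum_k\|u_k(0)\|^2\ge3/4$, and that $\sum_k\|r_k(t)\|^2\le\varepsilon^2$ on $[0,T]$, where
$$r_k=i\partial_tu_k+\partial_x^2u_k-4k\,u_k-\sum_{|l|\le N}K_{k-l}u_l.\tag{4.1}$$
The *size* of the system is $(2N+1)\sum_j\|K_j\|_\infty$.

**Lemma 4.1.** *There is $c>0$ such that, for all small $T$, there is an $\varepsilon$-hidden system on $[0,T]$ of size at most $e^{-c/T}$, with $\varepsilon=\exp(-e^{c/T})$.*

*Proof.* The constants $c,C$ depend only on $b$ and may change from line to line.

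**Step 1: A truncated Gaussian.** Let $H(t,x)$ be the positive multiple of
$$(8T+it)^{-1/2}\exp\Big(-\frac{x^2}{4(8T+it)}\Big)$$
such that $\int_{\mathbb R}|H(t,x)|^2\frac{dx}{2\pi}=1$ for real $t$. It solves $i\partial_tH+\partial_x^2H=0$. It is holomorphic in $t$ on the disc $|t|\le4T$, where
$$|H|\le CT^{-1/4}e^{-x^2/(144T)}.$$
Take a real $\chi\in C_c^\infty(-2b,2b)$ equal to $1$ on $[-b,b]$, and set
$$m(t)=\int_{\mathbb R}\chi^2H(t,x)\overline{H(\bar t,x)}\,\frac{dx}{2\pi},\qquad w=m^{-1/2}\chi H,\qquad f=(i\partial_t+\partial_x^2)w.$$
Without $\chi^2$, the integral would equal $1$ by analytic continuation. So $m=1+O(e^{-c/T})$ on the disc, and $w$ is holomorphic there with $|w|\le CT^{-1/4}$. For real $t$ we have $\|w(t)\|=1$. Moreover
$$f=m^{-1/2}[\partial_x^2,\chi]H+i(m^{-1/2})'\chi H.$$
By Cauchy's estimates, $f$, $\partial_tf$ and $\partial_t^2f$ are uniformly $O(e^{-c/T})$ for real $|t|\le3T$.

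**Step 2: A Hermitian kernel.** The number $\langle f,w\rangle=\int f\bar w$ is real, because $\|w(t)\|$ is constant. Hence
$$K(t,x,y)=f(t,x)\overline{w(t,y)}+w(t,x)\overline{f(t,y)}-\langle f,w\rangle\,w(t,x)\overline{w(t,y)}\tag{4.2}$$
is Hermitian, and $K(t)w(t)=f(t)$. Multiply $K$ by $\beta(t/T)$, where $\beta\in C_c^\infty(-3,3)$ is real and equals $1$ on $[-2,2]$. Extend the result with period $\pi/2$ and expand it as $\sum_jK_je^{4ijt}$. The $K_j$ have the required symmetry. Two integrations by parts give, for some fixed $c_0>0$ and all small $T$,
$$\sum_{j\in\mathbb Z}\|K_j\|_\infty\le e^{-c_0/T}.$$

**Step 3: Removing the time dependence.** We use Howland's device [8] of treating time as an additional variable. Fix a real $\gamma\in C_c^\infty(-1,1)$ with $\int\gamma^2=\pi/2$ and $|\gamma^{(p)}|\le C^{p+1}p!^2$ for all $p$. For $0\le t\le T$, set
$$Y(t,s,x)=T^{-1/2}\gamma\Big(\frac{s-t}T\Big)w(s,x).$$
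This is supported in $-T<s<2T$. Extend it with period $\pi/2$ in $s$, and write $Y=\sum_ku_k(t,x)e^{4iks}$. Then
$$(i\partial_t+i\partial_s+\partial_x^2)Y=K(s)Y,$$
that is,
$$i\partial_tu_k+\partial_x^2u_k-4k\,u_k=\sum_{l\in\mathbb Z}K_{k-l}u_l.$$
Each $u_k$ vanishes for $x\notin I$, and $\sum_k\|u_k(t)\|^2=1$. Cauchy's estimates for $w$ and Leibniz's rule give $|\partial_s^pY|\le CT^{-1}(C/T)^pp!^2$. Optimizing in $p$,
$$\|u_k(t)\|\le CT^{-1}e^{-c\sqrt{T|k|}}.$$

**Step 4: Truncation.** Keep the indices $|k|\le N=\lfloor e^{c_0/(2T)}\rfloor$. The size is then at most $3e^{-c_0/(2T)}$. The residual is $r_k=\sum_{|l|>N}K_{k-l}u_l$. By Young's inequality, for small $T$,
$$\Big(\sum_k\|r_k\|^2\Big)^{1/2}\le\Big(\sum_{|l|>N}\|u_l\|^2\Big)^{1/2}\le\exp\big(-e^{c_0/(5T)}\big).$$
The same tail bound gives $\sum_{|k|\le N}\|u_k(0)\|^2\ge3/4$. The lemma holds with $c=c_0/5$. ∎

For a vector $\xi$, let $\xi'$ be obtained by exchanging its first two coordinates. Put $\theta(\phi)=\cos\phi\;e_2+\sin\phi\;e_3$. The following lemma is proved in Appendix A.

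**Lemma 4.2.** *The tori of Theorem 1.2 have the following property. Let $N\ge0$, and let $\sigma_0,\sigma_1>0$ be rationals such that angles $\phi_k\in(0,\pi/2)$, $|k|\le N$, are defined by $\sin^2\phi_k=\sigma_0+k\sigma_1$. Then there are a sequence $\lambda\to\infty$ and frequencies $\xi_k=\xi_k(\lambda)\in\Gamma^*\cap e_1^\perp$ such that*
$$|\xi_k|^2-\lambda^2\to4k,\qquad\xi_k/\lambda\to\theta(\phi_k).$$

Call a real trigonometric polynomial *oblique* if each of its frequencies $p$ satisfies $p_1p_2\ne0$. The zero polynomial is oblique.

**Lemma 4.3.** *Let $M$ and $\omega$ be as in Theorem 1.2, let $V_0$ be oblique, and let $\varepsilon>0$. Consider an $\varepsilon$-hidden system on $[0,T]$ of size $\mu$. Then there are an oblique $W$ with $\|W\|_\infty\le4\mu$ and a unit vector $u^0$ such that*
$$\big\|e^{-it(-\Delta+V_0+W)}u^0\big\|_{L^2(\omega)}\le3(1+T)\varepsilon,\qquad0\le t\le T.$$

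*Proof.* **Step 1: Finitely many modes.** Replace $u_k$ and $K_j$ by symmetric partial Fourier sums of high order in the space variables. The symmetry of the kernels is preserved. Since all these functions are smooth, we may assume that the size is at most $2\mu$ and that
$$\sum_k\|u_k(0)\|^2\ge\tfrac12,\qquad\sum_k\|r_k(t)\|^2\le4\varepsilon^2,\qquad\sum_k|u_k(t,x)|\le\varepsilon\ \text{ for }x\notin I.$$

**Step 2: Directions.** Since $V_0$ is oblique, only finitely many $\phi\in(\pi/8,\pi/6)$ satisfy $\theta(\phi)\cdot p=0$ or $\theta(\phi)'\cdot p=0$ for some frequency $p$ of $V_0$. Choose $\sigma_0,\sigma_1$ so that all the $\phi_k$ lie in a subinterval of $(\pi/8,\pi/6)$ free of such angles. Take $\xi_k$ from Lemma 4.2. We obtain two families of distinct unit vectors, $\theta(\phi_k)$ and $\theta(\phi_k)'$.

Let $A_1,A_2,A_3$ be three of these vectors, with angles $\varphi_1,\varphi_2,\varphi_3$. Assume that $A_1$ and $A_2$ belong to different families and that $A_3\ne A_2$. We claim that
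$$|A_1-A_2+A_3|^2-1=2(A_1-A_2)\cdot(A_3-A_2)\ne0.\tag{4.3}$$
If $A_3$ is in the family of $A_1$, the scalar product equals
$$1+\cos(\varphi_1-\varphi_3)-\sin\varphi_2\,(\sin\varphi_1+\sin\varphi_3)>0.$$
If $A_3$ is in the family of $A_2$, put $h=(\varphi_3-\varphi_2)/2\ne0$. The scalar product equals
$$2\sin h\,\Big(\sin\varphi_1\cos\frac{\varphi_2+\varphi_3}2+\sin h\Big).$$
The bracket is at least $\sin\frac\pi8\cos\frac\pi6-\sin\frac\pi{48}>0$. This proves (4.3).

**Step 3: An approximate solution.** Define
$$W=\sum_{|k|,|l|\le N}\Big(K_{k-l}(x_1,x_2)\,e^{i(\xi_k-\xi_l')\cdot x}+K_{k-l}(x_2,x_1)\,e^{i(\xi_k'-\xi_l)\cdot x}\Big),$$
$$\tilde u=e^{-i\lambda^2t}\sum_{|k|\le N}\Big(u_k(t,x_1)\,e^{i\xi_k\cdot x}+u_k(t,x_2)\,e^{i\xi_k'\cdot x}\Big).$$
The symmetry of the kernels makes $W$ real, and $\|W\|_\infty\le4\mu$. We have $|\tilde u|\le2\varepsilon$ on $\omega$. For large $\lambda$, the potential $W$ is oblique and the summands of $\tilde u$ are orthogonal, so $\|\tilde u(0)\|\ge1$.

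Call *non-resonant* a term $g(t)e^{-i\lambda^2t}e^{iq\cdot x}$ in which $g$ is smooth and independent of $\lambda$, and $q=q(\lambda)$ satisfies $\big||q|^2-\lambda^2\big|\to\infty$. We sort the terms of $(V_0+W)\tilde u$.

- A term of $V_0\tilde u$ has frequency $\xi_k+p+je_1$ or $\xi_k'+p+je_2$, with $p$ a frequency of $V_0$ and $j$ fixed. In the first case $|q|^2-\lambda^2=2\lambda\,\theta(\phi_k)\cdot p+o(\lambda)$, and the second case is symmetric. These terms are non-resonant.
- A term of $W\tilde u$ has frequency $\lambda(A_1-A_2+A_3)+o(\lambda)$, where $A_1-A_2$ comes from $W$ and $A_3$ from $\tilde u$. If $A_3\ne A_2$, it is non-resonant by (4.3).
- The terms with $A_3=A_2$ are $e^{-i\lambda^2t}K_{k-l}(x_1,x_2)u_l(t,x_2)e^{i\xi_k\cdot x}$ and their mirror images. Averaging the amplitude in $x_2$ gives $(K_{k-l}u_l)(t,x_1)$. The other Fourier modes of the amplitude have $p_2\ne0$, and for them $|\xi_k+p|^2-\lambda^2=2\lambda p_2\cos\phi_k+o(\lambda)$. They are non-resonant.

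Put $\mathcal L=i\partial_t+\Delta-V_0-W$. By (4.1), and since $|\xi_k|^2-\lambda^2\to4k$,
$$\mathcal L\tilde u=e^{-i\lambda^2t}\sum_k\Big(r_k(t,x_1)e^{i\xi_k\cdot x}+r_k(t,x_2)e^{i\xi_k'\cdot x}\Big)+Z+o(1).$$
Here $Z$ is a sum of a fixed number of non-resonant terms, and $o(1)$ is taken in $L^\infty(0,T;L^2(M))$. For large $\lambda$ the displayed sum has norm at most $2\sqrt2\,\varepsilon$, by orthogonality.

**Step 4: Correction.** Divide each term of $Z$ by its own $\lambda^2-|q|^2$, and call the resulting sum $z$. Since $V_0+W$ is bounded uniformly in $\lambda$, we have $z=o(1)$ and $\mathcal Lz=Z+o(1)$. Duhamel's formula, applied to $\tilde u-z$, shows that the exact solution with datum $\tilde u(0)$ stays within $2\sqrt2\,T\varepsilon+o(1)$ of $\tilde u$ in $L^2$. It remains to take $\lambda$ large and $u^0=\tilde u(0)/\|\tilde u(0)\|$. ∎

*Proof of Theorem 1.2.* Let $c$ be given by Lemma 4.1, fix $\varepsilon_0>0$, and start from $V_0=0$. Suppose that the oblique potential $V_{n-1}$ and the numbers $\varepsilon_0,\dots,\varepsilon_{n-1}$ have been constructed. Choose $T_n\le1/n$ so small that Lemma 4.1 applies and
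$$4e^{-c/T_n}\le2^{-n}\min_{m<n}\varepsilon_m.$$
Put $\varepsilon_n=\exp(-e^{c/T_n})$. Lemmas 4.1 and 4.3, with $V_{n-1}$ as the given potential, provide $W_n$ and a unit vector $u_n^0$. Set $V_n=V_{n-1}+W_n$, which is again oblique.

The sequence $V_n$ converges uniformly to a real continuous $V$, with $\|V\|_\infty\le\varepsilon_0$ and $\|V-V_n\|_\infty\le\varepsilon_n$. By Duhamel's formula,
$$\|e^{-it(-\Delta+V)}u_n^0\|_{L^2(\omega)}\le7\varepsilon_n,\qquad0\le t\le T_n.$$
Hence $\mathcal C(T_n,V)\ge1/(7\varepsilon_n)$. The theorem follows after decreasing $c$ and discarding finitely many $n$. ∎

A single pair of waves already has a consequence in dimension two.

**Corollary 4.4.** *Let $M=\mathbb T^2$, and assume that $\omega$ misses a cross. There is $m>0$ such that, for every $T>0$,*
$$\sup\{\mathcal C(T,V):\ V\in C^\infty(\mathbb T^2;\mathbb R),\ \|V\|_\infty\le m\}=\infty.$$

*Proof.* Take a real $w\in C_c^\infty(I)$ with $\|w\|=1$, and define $K_0$ by (4.2) with $f=w''$. With $N=0$ and $u_0(t,x)=w(x)$, this is an $\varepsilon$-hidden system for every $\varepsilon$ and $T$. Repeat the proof of Lemma 4.3 with $V_0=0$, $\phi_0=0$, $\xi_0=\lambda e_2$ and $\lambda\in\mathbb N$. The only triples in (4.3) have $A_3=A_1$, and the scalar product equals $2$. This gives the claim with $m=4\|K_0\|_\infty$. ∎

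## 5. Further comments and questions

Theorems 1.1 and 1.2 determine in which dimensions a bound $\exp(CT^{-\gamma})$ holds for all rectangular tori, open sets and bounded potentials: it holds for $d=2$ and fails for every $d\ge3$. They leave the following questions open.

• **The optimal exponent in dimension two**

By Theorem 1.1 and Miller's lower bound, the best $\gamma$ valid for all bounded potentials lies in $[1,2]$. We have not determined it. By (1.2) and Proposition 1.4, any loss over $e^{C/T}$ is tied to the frequencies between $T^{-1}$ and $T^{-2}$. In that range the count of Lemma 2.2 is no longer available.

• **The cubic three-dimensional torus**

Theorem 1.2 does not cover $\mathbb T^3$. There the energies of the hidden waves are sums of two squares, and we have no substitute for Lemma 4.2.

• **Smooth potentials and upper bounds for $d\ge3$**

The potentials of Theorem 1.2 are only shown to be continuous, because $\lambda$ is chosen last. Does the failure persist for smooth potentials? We also do not know whether a doubly exponential upper bound holds in general.

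## Appendix A. Lattice points with prescribed energies

*Proof of Lemma 4.2.* **The case $M=\mathbb T^d$, $d\ge4$.** By Duke and Schulze-Pillot [5], the sets
$$\{\xi/\sqrt n:\ \xi\in\mathbb Z^3,\ |\xi|^2=n\}$$
become equidistributed on the unit sphere as $n\to\infty$ with $n\not\equiv0,4,7\pmod8$. Let $\lambda^2\to\infty$ through integers congruent to $1$ modulo $4$. Apply this result to $n=\lambda^2+4k$, in the lattice spanned by $e_2,e_3,e_4$.

**The case $d=3$.** Here $\Gamma^*=\mathbb Z^2\times\kappa\mathbb Z$ with $\kappa=1/\ell$. Fix $N,\sigma_0,\sigma_1$ and a rational $\epsilon>0$. Let $\mathcal U$ be the set of $\kappa>0$ for which there are $\lambda>1/\epsilon$ and $\xi_k=(0,a_k,\kappa b_k)$, with $a_k,b_k\in\mathbb Z$, such that
$$\big||\xi_k|^2-\lambda^2-4k\big|<\epsilon,\qquad|\xi_k/\lambda-\theta(\phi_k)|<\epsilon,\qquad|k|\le N.$$
This set is open. There are countably many choices of the parameters, so by Baire's theorem it suffices to show that $\mathcal U$ is dense.

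Let $\kappa_0>0$ be rational. Choose angles $\tilde\phi_k$ with rational sine and cosine such that
$$|\tilde\phi_k-\phi_k|<\epsilon/2,\qquad4\,|\sin^2\tilde\phi_k-\sin^2\phi_k|<\epsilon\sigma_1.$$
Let $L$ be a large integer for which $a_k=L\cos\tilde\phi_k$ and $b_k=L\kappa_0^{-1}\sin\tilde\phi_k$ are all integers. Set
$$\kappa^2=\kappa_0^2\Big(1+\frac4{\sigma_1L^2}\Big),\qquad\lambda^2=L^2+\frac{4\sigma_0}{\sigma_1}.$$
Then
$$|\xi_k|^2-\lambda^2-4k=\frac4{\sigma_1}\big(\sin^2\tilde\phi_k-\sin^2\phi_k\big).$$
As $L\to\infty$, we have $\xi_k/\lambda\to\theta(\tilde\phi_k)$ and $\kappa\to\kappa_0$. So $\kappa\in\mathcal U$ for large $L$, and $\kappa_0$ lies in the closure of $\mathcal U$. ∎
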